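\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\RR{\mathbb R}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\Kcal{\mathcal K}
\newcommand\Ncal{\mathcal N}
\newcommand\Bcal{\mathcal B}
\newcommand\Jcal{\mathcal J}
\newcommand\Ical{\mathcal I}
\newcommand\Ucal{\mathcal U}
\newcommand\lo{\mathrm{lo}}
\newcommand\hi{\mathrm{hi}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Quasilinear wave equations in two space dimensions have\\
bounded top-order energy down to the sharp Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dong, LeFloch and Lei proved that small, compactly supported solutions of two-dimensional quasilinear wave equations with a quadratic null form have uniformly bounded top-order energy. Their data lie in $H^{N+1}\times H^N$, where $N\ge4$ is an integer. We prove global existence and the uniform bound for every real $N>7/4$. This goes below the range $N>2$ of the classical local theory and reaches the exponent of the local theory of Smith and Tataru. The solutions also scatter and decay at exactly the linear rate. The range of $N$ is optimal: for every null form outside two explicit linear subspaces, there are smooth data, arbitrarily small in $H^{11/4}\times H^{7/4}$, whose solutions break down in finite time.
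\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.}
Alinhac \cite{Alinhac} showed that the null condition gives global existence for quasilinear wave equations in two space dimensions, if the data are small, smooth and compactly supported. His bound for the top-order energy grows with time. Dong, LeFloch and Lei \cite{DLL} proved that this growth does not occur. For small data in $H^{N+1}\times H^N$, with $N\ge4$ an integer, they bound all energies of order at most $N$ uniformly in time, and they obtain $|w|\lesssim t^{-1/2+\delta/2}$ and $|\del w|\lesssim t^{-1/2}$. In this paper we determine the values of $N$ for which such a theorem holds.

\paragraph{Other models.}
For a general equation $g^{\alpha\beta}(\del w)\del_\alpha\del_\beta w=0$ in $\RR^{1+2}$, energy estimates give local solutions when $N>2$. Smith and Tataru \cite{ST} lowered this to $N>7/4$ by proving Strichartz estimates for the rough metric. Ai, Ifrim and Tataru \cite{AIT} went further for the time-like minimal surface equation, which has additional structure. These results are local in time. In three space dimensions, global existence under the null condition with few derivatives has been studied by Hidano and Yokoyama \cite{HiYo} and by Zhang and Zhou \cite{ZZ}, within the range of the classical local theory.

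\paragraph{Main result.}
Let $m=\mathrm{diag}(-1,1,1)$ and $\Box=m^{\alpha\beta}\del_\alpha\del_\beta$. Greek indices run over $0,1,2$, the indices $a,b,c$ run over $1,2$, and repeated indices are summed. We study
\begin{equation}\label{eq:main}
\Box w=P^{\gamma\alpha\beta}\del_\gamma w\,\del_\alpha\del_\beta w,
\qquad (w,\del_tw)(2,\cdot)=(w_0,w_1).
\end{equation}
The constants $P^{\gamma\alpha\beta}=P^{\gamma\beta\alpha}$ define a trilinear form $P$. The null condition requires $P(\xi,\xi,\xi)=0$ whenever $m(\xi,\xi)=0$. By polynomial division, it is equivalent to
\begin{equation}\label{eq:null}
P(\xi,\xi,\xi)=\ell(\xi)\,m(\xi,\xi)\qquad\text{for a linear form }\ell .
\end{equation}
We write $r=|x|$. The admissible vector fields are
\[
\Gamma\in\{\del_\alpha,\quad L_a=x_a\del_t+t\del_a,\quad \Omega=x_1\del_2-x_2\del_1,\quad S=t\del_t+x_a\del_a\},
\]
and $\Gamma^I$ denotes a product of $|I|$ of them.

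\begin{theorem}\label{thm:main}
Assume \eqref{eq:null}, and let $N>7/4$ be a real number. There is $\eps_0>0$ with the following property. If $w_0,w_1$ are supported in $\{r\le1\}$ and
\[
\eps:=\|w_0\|_{H^{N+1}}+\|w_1\|_{H^N}\le\eps_0,
\]
then \eqref{eq:main} has a unique solution with $(w,\del_tw)\in C([2,\infty);H^{N+1}\times H^N)$ and $\del^2w\in L^4_{\rm loc}([2,\infty);L^\infty)$. Its energy is uniformly bounded up to the top order:
\begin{equation}\label{eq:top}
\|\del\Gamma^Iw\|_{L^\infty([2,\infty);H^{N-|I|})}\lesssim\eps,\qquad |I|\le N.
\end{equation}
The solution is supported in $\{r\le t-1\}$, where it satisfies
\begin{equation}\label{eq:decay}
|w|\lesssim\eps\,t^{-1/2}(t-r)^{-1/2},\qquad |\del w|\lesssim\eps\,t^{-1/2}(t-r)^{-3/2}.
\end{equation}
Moreover, there is a solution of $\Box w^+=0$ such that $\|\del(w-w^+)(t)\|_{H^N}\to0$ as $t\to\infty$.
\end{theorem}

The rates in \eqref{eq:decay} are those of the fundamental solution, so they cannot be improved even when $P=0$. To discuss the range of $N$, we call $P$ \emph{exceptional} if $\ell=0$ or if $P^{\gamma\alpha\beta}=\ell^\gamma m^{\alpha\beta}$. These conditions define two proper subspaces of the space of null forms. For example, $\Box w=\del_t(|\del_tw|^2-|\nabla w|^2)$ is not exceptional.

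\begin{theorem}\label{thm:sharp}
Assume \eqref{eq:null}, and suppose that $P$ is not exceptional. There are data in $C_c^\infty(\{r<1\})$, of arbitrarily small norm in $H^{11/4}\times H^{7/4}$, for which \eqref{eq:main} has no $C^2$ solution on $[2,3]\times\RR^2$.
\end{theorem}

A solution with $\del w$ small and $\del^2w\in L^1_{\rm loc}L^\infty$ stays smooth if its data are smooth. Hence, for $P$ not exceptional, \emph{Theorem \ref{thm:main} holds if and only if $N>7/4$}. Among integers, the exact range is $N\ge2$. The exceptional equations are linearly degenerate, and we do not claim that $7/4$ is optimal for them.

\paragraph{Earlier work on related questions.}
The closest results are \cite{DLL} and the theorem of Li \cite{Li}, who obtained the uniform bound for $N\ge5$ without using Lorentz boosts; see also \cite{CLXZ}. Cai, Lei and Masmoudi \cite{CLM} had proved such a bound for a special class of null forms. Data without compact support are treated in \cite{CLM,HouYin}, exterior domains in \cite{HYY}, and scattering of regular solutions in \cite{HLW}. To our knowledge, even global existence for a general null form was not known for $N<4$.

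The main contribution of this paper is Theorem \ref{thm:main}. Theorem \ref{thm:sharp} adapts Lindblad's construction \cite{Lindblad}, in which a plane wave is cut off along a parabola. Two-dimensional versions of it were given by Ohlmann \cite{Ohlmann}, for an equation without null structure and in a space logarithmically larger than $H^{11/4}\times H^{7/4}$, and by An, Chen and Yin \cite{ACY} for fluid equations.

\paragraph{Main difficulty.}
Both the ghost weight estimate of \cite{Alinhac} and the conformal estimate of \cite{DLL} use the bound $|\del^2w|\lesssim\eps t^{-1/2}$, together with decay in $t-r$. When $N\le2$, the function $\del^2w$ need not be bounded at all. The estimates of \cite{ST} control it in $L^4_tL^\infty_x$ on time intervals of unit length. Combined with vector fields, they give only a decay $t^{-c}$, where $c\to0$ as $N\to7/4$. We therefore need a conformal energy estimate which requires essentially no decay of the second derivatives.

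\paragraph{Strategy of the proof.}
Let $w^\lambda$ be the solution whose data are smoothed at frequency $\lambda$. We estimate the increments $w^\lambda-w^{\lambda/2}$ by a frequency envelope in the sense of Tao \cite{Tao}. This scheme, and the use of \cite{ST} as a short-time input, follow \cite{AIT}. The conformal multiplier is adapted to the metric, as in \cite{MaHuang,DLL}, but we integrate over slices of constant $t$.

The new step is to split the solution, for $t\sim T$, at frequency $T$. The second derivatives of the low part are bounded by $t^{-1/2}$ times a function of $u\sim t-r$ which is square integrable with a weight. We build Alinhac's ghost weight from this function, so that the weight depends on the solution. The first derivatives of the high part are $O(\eps t^{-1})$. This is small enough to remove its contribution by explicit cubic corrections to the conformal current. Correcting the energy rather than the equation is the idea of the modified energy method \cite{HITW}, and a normal form argument for the standard energy of \eqref{eq:main} appears in \cite{Li}.

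\paragraph{Outline.}
Section \ref{sec:basic} collects null form, energy and Strichartz estimates. Section \ref{sec:conf} derives the conformal identity and its corrections. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Sections \ref{sec:proof} and \ref{sec:sharp}.

\section{Basic energy and Strichartz estimates}\label{sec:basic}

\subsection{Notation}

In Sections \ref{sec:basic} and \ref{sec:conf}, the functions $f,v,W$ are smooth and supported in $\Kcal=\{t\ge2,\ t-r\ge1/2\}$. We set
\[
y=x/t,\qquad s=\sqrt{t^2-r^2},\qquad u=s^2/t=t(1-|y|^2).
\]
Thus $t-r\le u\le2(t-r)$ and $1/2\le u\le t$. The norm of $L^2(\RR^2)$ is $\|\cdot\|$, and
\[
|f|_j=\sum_{|I|\le j}|\Gamma^If|,\qquad \|f\|_{(j)}=\big\||f|_j\big\|.
\]
A \emph{symbol} is a function which is bounded on $\Kcal$ together with all its $\Gamma$-derivatives. A vector field is \emph{tame} if it is a combination of admissible fields with symbols as coefficients. We have
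\begin{gather*}
L_at=ty_a,\qquad L_ay_b=\delta_{ab}-y_ay_b,\qquad L_au=-uy_a,\qquad \del_tu=1+|y|^2,\\
u\del_t=S-y_aL_a,\qquad \del_a=t^{-1}L_a-y_a\del_t,\qquad \Omega=y_1L_2-y_2L_1 .
\end{gather*}
It follows that $y_a$, $1/u$ and $u/t$ are symbols and that $u\del_\alpha$ is tame. Commutators of tame fields are tame. If $V$ is tame, then $Vt/t$, $Vu/u$ and the spacetime divergence $\dv V$ are symbols, and $u[V,\del_\alpha]$ is tame. We use these facts freely, as well as the consequences
\[
|\del f|_j\lesssim u^{-1}|f|_{j+1},\qquad |f|_1\lesssim|f|+|Sf|+|Lf|,\qquad\text{where } Lf=(L_1f,L_2f).
\]

\subsection{Null forms}

Write
\[
\Ncal(v,f)=P^{\gamma\alpha\beta}\del_\gamma v\,\del_\alpha\del_\beta f,\qquad \Bcal(v,f)=\Ncal(v,f)+\Ncal(f,v).
\]
The notation $\Ncal',\Bcal'$ refers to other tensors satisfying the null condition, which may change from term to term. We recall from \cite[Section 6.6]{Hormander} that
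\begin{equation}\label{eq:comm}
[\Box,\Gamma]\in\{0,2\Box\},\qquad \Gamma\Ncal(v,f)=\Ncal(\Gamma v,f)+\Ncal(v,\Gamma f)+\Ncal'(v,f).
\end{equation}
Every form $\Bcal(v,f)$ is the divergence of a bilinear expression in $\del v$ and $\del f$. Indeed, with subscripts denoting derivatives,
\begin{equation}\label{eq:div}
v_\gamma f_{\alpha\beta}+f_\gamma v_{\alpha\beta}=\del_\alpha(v_\gamma f_\beta)+\del_\beta(f_\gamma v_\alpha)-\del_\gamma(v_\alpha f_\beta).
\end{equation}
With $\xi=(1,-y)$, define
\begin{gather*}
V_1=tP^{\gamma\alpha\beta}\xi_\alpha\xi_\beta\del_\gamma,\qquad V_2=2P^{\gamma\alpha b}\xi_\gamma\xi_\alpha L_b,\qquad V=V_2-V_1,\\
Y_v=t(V_1v)\del_t+t(\del_tv)V_2+2P^{c\alpha b}\xi_\alpha(L_cv)L_b .
\end{gather*}

\begin{lemma}\label{lem:null}
The fields $V_1,V_2$ are tame, and
\begin{align}
t^2\Ncal(v,f)&=Y_v\del_tf+P^{\gamma ab}\del_\gamma v\,L_aL_bf+O(tu^{-2}|v|_1|f|_1)\label{eq:N1}\\
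&=t(V_1v\,\del_t^2f+\del_tv\,V_2\del_tf)+O(u^{-1}|v|_1|f|_2+tu^{-2}|v|_1|f|_1),\label{eq:N2}\\
|\Ncal(v,f)|&\lesssim t^{-1}u^{-2}|v|_1|f|_2,\label{eq:N3}\\
t^2\Bcal(v,f)&=\del_t(tV_1v\,\del_tf+tV_1f\,\del_tv)+V(t\,\del_tv\,\del_tf)\notag\\
&\qquad+O(|v|_1|f|_2+|v|_2|f|_1+t|v|_1|f|_1).\label{eq:N4}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:null}, $V_1=-\ell(\xi)u\del_t+P^{c\alpha\beta}\xi_\alpha\xi_\beta L_c$, which is tame. Put $L'_0=0$ and $L'_a=L_a$, so that $\del_\alpha=\xi_\alpha\del_t+t^{-1}L'_\alpha$. Since $\del\xi=O(t^{-1})$ and $[\del_t,L_b]=\del_b$,
\[
t^2\del_\alpha\del_\beta f=t^2\xi_\alpha\xi_\beta\del_t^2f+t(\xi_\alpha L'_\beta+\xi_\beta L'_\alpha)\del_tf+L'_\alpha L'_\beta f+O(t|\del f|).
\]
Contracting with $P^{\gamma\alpha\beta}\del_\gamma v$ gives \eqref{eq:N1}, and \eqref{eq:N2} and \eqref{eq:N3} follow. To obtain \eqref{eq:N4}, expand its right side and compare with \eqref{eq:N2}. The commutators, and the terms in which a derivative falls on $t$, are $O(t|v|_1|f|_1)$.
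\end{proof}

\subsection{Energy estimate and Sobolev inequalities}

Until the end of Section \ref{sec:conf}, $W$ is a function with $\sup|W|_1$ sufficiently small, and
\[
g^{\alpha\beta}=m^{\alpha\beta}-P^{\gamma\alpha\beta}\del_\gamma W,\qquad \Box_g=g^{\alpha\beta}\del_\alpha\del_\beta=\Box-\Ncal(W,\cdot).
\]

\begin{lemma}\label{lem:energy}
We have
\[
\|\del f(t)\|\lesssim\|\del f(2)\|+\int_2^t\Big(\|\Box_gf\|+\tau^{-1}\big\||W|_2|f|_1\big\|\Big)d\tau .
\]
\end{lemma}

\begin{proof}
Multiply $\Box_gf$ by $\del_tf$ and integrate. The resulting energy is comparable to $\|\del f\|^2$. The error terms are multiples of $P^{\gamma\alpha\beta}\del_\gamma\del_\alpha W\,\del_\beta f\,\del_tf$ and of $P(\del\del_tW,\del f,\del f)$. Both are $O(t^{-1}|W|_2|f|_1|\del f|)$. For the first, apply \eqref{eq:N3} to a form $\Ncal'(f,W)$. For the second, insert $\del_\alpha=\xi_\alpha\del_t+t^{-1}L'_\alpha$ and use $P(\xi,\xi,\xi)=O(u/t)$.
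\end{proof}

\begin{lemma}\label{lem:sob}
\emph{(i)} At each time, $s|f|\lesssim\|f\|^{1/2}\|f\|_{(2)}^{1/2}$.

\emph{(ii)} Let $0<\rho<k$, and let $f_\lambda$ be functions on $\RR^2$ indexed by dyadic $\lambda\ge1$. If $\|f_\lambda\|_{H^j}\le a_\lambda\lambda^{j-\rho}$ for $j=0$ and $j=k$, then $\|\sum f_\lambda\|_{H^\rho}^2\lesssim\sum a_\lambda^2$.
\end{lemma}

\begin{proof}
For (i), apply Agmon's inequality $\|\cdot\|_{L^\infty}^2\lesssim\|\cdot\|_{L^2}\|\cdot\|_{H^2}$ on a coordinate domain of unit size. Use the coordinates $y$ if $|y|\le1/2$, and the coordinates $(\log(t-r),\theta)$ otherwise, where $\theta$ is the polar angle. In both cases the coordinate derivatives of order $j$ are $O(|f|_j)$, and $dx$ is comparable to $s^2$ times the coordinate measure.

For (ii), the Littlewood--Paley piece of $f_\lambda$ at frequency $\nu$ has $H^\rho$ norm at most $Ca_\lambda\min\{(\nu/\lambda)^\rho,(\lambda/\nu)^{k-\rho}\}$. Now apply Young's inequality for sequences.
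\end{proof}

\subsection{Strichartz estimate}

We use the following part of the main theorem of \cite[Section 1.1]{ST}, whose definition of well-posedness includes these linear estimates. The unknown may be vector valued, as is needed for metrics depending on first derivatives; see also \cite[Section 1.2]{AIT}.

\begin{theorem}[Smith--Tataru]\label{thm:ST}
Let $\eta>0$. In $\RR^{1+2}$ consider the equation
\[
\tilde g^{\alpha\beta}(U)\del_\alpha\del_\beta U=q^{\alpha\beta}(U)(\del_\alpha U,\del_\beta U).
\]
Assume that the $\tilde g^{\alpha\beta}$ are scalar and close to $m^{\alpha\beta}$, that $\tilde g^{00}=-1$, and that $\tilde g$ and the bilinear maps $q^{\alpha\beta}$ are smooth in $U$ and bounded with all derivatives. There are $\tau_0\in(0,1]$ and $C$ such that the following holds. Let $U$ be a smooth solution on a time interval $\Ical$ of length $\tau_0$, compactly supported in $x$, with $\|(U,\del_tU)\|_{H^{7/4+\eta}\times H^{3/4+\eta}}\le1$ on $\Ical$. Then, for each $t'\in\Ical$, the solutions of $\tilde g^{\alpha\beta}(U)\del_\alpha\del_\beta z=0$ satisfy
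\[
\|\langle D_x\rangle^{-3/4-\eta}\del z\|_{L^4(\Ical;L^\infty)}\le C\|(z,\del_tz)(t')\|_{H^1\times L^2}.
\]
\end{theorem}

Fix $0<\eta<1/4$. Suppose that $\Box W=\Ncal(W,W)$ and that
\begin{equation}\label{eq:SThyp}
\sup_{\Ical}\big(\|\del W\|_{H^{7/4+\eta}}+\|\del^2W\|_{H^{3/4+\eta}}\big)+\|\del^2W\|_{L^2(\Ical;L^\infty)}\le1 .
\end{equation}
Then $U=\del W$ solves $g^{\alpha\beta}\del_\alpha\del_\beta U_\mu=P^{\gamma\alpha\beta}\del_\mu U_\gamma\del_\alpha U_\beta$. We divide by $-g^{00}$ and modify the coefficients away from $U=0$. Theorem \ref{thm:ST} and Duhamel's formula then give
\begin{equation}\label{eq:ST}
\|\langle D_x\rangle^{-3/4-\eta}\del z\|_{L^4L^\infty}\lesssim\|\Box_gz\|_{L^1L^2}
\end{equation}
on $\Ical$, whenever $z$ vanishes near an endpoint of $\Ical$. We need a version with one derivative less.

\begin{lemma}\label{lem:str}
Let $W$ be as above. Let $z$ and $Z^\alpha$ be smooth and compactly supported in $x$, with $\Box z-\Bcal(W,z)=\del_\alpha Z^\alpha$. With all norms taken over $\Ical$, set
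\[
a_0=\|z\|_{L^2L^2}+\|Z\|_{L^1L^2},\qquad a_1=\|\del z\|_{L^2L^2}+\|\Box_gz\|_{L^1L^2}.
\]
Then $\|z\|_{L^4L^\infty}\lesssim\lambda^{3/4+\eta}(a_0+\lambda^{-1}a_1)$ for every $\lambda\ge1$.
\end{lemma}

\begin{proof}
Translate time so that $\Ical=[0,\tau_0]$. We prove the bound on $[\tau_0/2,\tau_0]$. The other half follows by reversing time. By \eqref{eq:div}, the equation reads $\del_\alpha(G^{\alpha\beta}\del_\beta z)=\del_\alpha Z^\alpha$, where $G-m$ is linear in $\del W$ and the symmetric part of $G$ is $g$.

Choose $k\in C_c^\infty((0,\tau_0/8)\times\RR^2)$ with integral $1$. For dyadic $\nu\ge1$, let $k_\nu=\nu^3k(\nu\,\cdot)$ and $z_\nu=k_\nu*z$, with convolution in spacetime. At a point $p$ with $t\ge\tau_0/8$, an integration by parts gives
\begin{multline*}
\Box_gz_\nu(p)=(\del_\alpha k_\nu*Z^\alpha)(p)\\
+\int\Big[\del_\alpha\del_\beta k_\nu(p')\big(G^{\alpha\beta}(p)-G^{\alpha\beta}(p-p')\big)+\del_\alpha k_\nu(p')\,\del_\beta G^{\alpha\beta}(p-p')\Big]z(p-p')\,dp'.
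\end{multline*}
Since $\|G-G(\cdot-p')\|_{L^2L^\infty}\lesssim|p'|$, Minkowski's inequality yields $\|\Box_gz_\nu\|_{L^1L^2}\lesssim\nu a_0$. The $L^2L^2$ norms of $z_\nu$ and $\del z_\nu$ obey the same bound.

Let $\zeta(t)$ vanish for $t\le\tau_0/8$ and equal $1$ for $t\ge\tau_0/4$. Applying \eqref{eq:ST} to $\zeta z_\nu$ and to $\zeta z$, we obtain
\[
\|\langle D_x\rangle^{-3/4-\eta}\del z_\nu\|_{L^4([3\tau_0/8,\tau_0];L^\infty)}\lesssim\min(\nu a_0,\ a_0+a_1).
\]
Now write
\[
z=k_1*z_1+\sum_\nu(k_{2\nu}-k_\nu)*(z_{2\nu}+z_\nu).
\]
The first term is $O(a_0)$ pointwise. We have $k_{2\nu}-k_\nu=\nu^{-1}\del_\alpha k^\alpha_\nu$, where $k^\alpha(p)=\int_1^2\tau^2p^\alpha k(\tau p)\,d\tau$, and $\|\langle D_x\rangle^{3/4+\eta}k^\alpha_\nu\|_{L^1}\lesssim\nu^{3/4+\eta}$. The term with index $\nu$ therefore has $L^4L^\infty$ norm at most $C\nu^{-1/4+\eta}\min(\nu a_0,a_0+a_1)$. We sum over $\nu\le\lambda$ and $\nu>\lambda$ separately.
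\end{proof}

\section{Conformal energy for the linearized operator}\label{sec:conf}

\subsection{The conformal current}

Let $K=(t^2+r^2)\del_t+2tx_a\del_a=t(S+y_aL_a)$. Direct computation gives
\begin{equation}\label{eq:flat}
\begin{gathered}
t^2\Box=L_aL_a-(K+t)\del_t-S,\qquad [\del_t,K+t]=2S+1,\\
[L_a,K+t]=y_a(K+t)+uL_a,\qquad Ku=u^2,\qquad t^2\dv(t^{-2}K)=2t+2u.
\end{gathered}
\end{equation}
We define
\[
Y=Y_W,\qquad X=K+Y,\qquad \chi=(X+t)f,\qquad Q=g^{ab}L_af\,L_bf .
\]
The field $Y$ is a sum of tame fields multiplied by factors $tu^{-1}\Gamma W$. Hence, for any tame field $V'$,
\begin{equation}\label{eq:Y}
\begin{gathered}
|Yf|\lesssim t|W|_1|f|_1,\qquad |Yu|\lesssim t|W|_1,\qquad |\chi|\lesssim t|f|_1,\\
|[V',Y]f|\lesssim t|W|_2|f|_1,\qquad |t^2\dv(t^{-2}Y)|\lesssim t|W|_2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:R}
We have
\begin{gather}
X\del_tf=g^{ab}L_aL_bf-t^2\Box_gf+O(t|f|_1),\label{eq:Xdt}\\
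\del_t\chi=L_a(g^{ab}L_bf)+(S+1)f+R,\label{eq:dtchi}
\end{gather}
where $|R|\lesssim t|W|_2|f|_1+t^2|\Box_gf|$. More precisely,
\begin{equation}\label{eq:R}
R=t\big(\del_t^2W\,Vf-V\del_tW\,\del_tf\big)-t^2\big(\Box f-\Bcal(W,f)\big)+O\big((|W|_2+tu^{-2}|W|_1)|f|_1\big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $\equiv$ means equality up to the error term in \eqref{eq:R}. By \eqref{eq:flat} and \eqref{eq:N1},
\[
t^2\Box_gf\equiv g^{ab}L_aL_bf-(X+t)\del_tf-Sf,
\]
and here the error is only $O(tu^{-2}|W|_1|f|_1)$. This gives \eqref{eq:Xdt}. It also gives \eqref{eq:dtchi}, with $R\equiv[\del_t,Y]f-t^2\Box_gf$. Next, $\Box_gf=\Box f-\Bcal(W,f)+\Ncal(f,W)$. The definition of $Y$ and \eqref{eq:N2} show that
\[
[\del_t,Y]f\equiv t(V_1\del_tW\,\del_tf+\del_t^2W\,V_2f),\qquad
t^2\Ncal(f,W)\equiv t(V_1f\,\del_t^2W+\del_tf\,V_2\del_tW).
\]
The first relation implies the bound on $R$, and subtracting the second gives \eqref{eq:R}.
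\end{proof}

For a vector field $\Jcal$, we write $\Jcal(t)$ and $\Jcal(u)$ for the derivatives of $t$ and $u$ along $\Jcal$. The flat conformal energy density is
\[
e(f)=|(S+1)f|^2+|Lf|^2+|\Omega f|^2 .
\]

\begin{proposition}\label{prop:J}
The current $\Jcal=t^{-2}\big(\chi^2\del_t-2\chi g^{ab}(L_bf)L_a+QX\big)$ satisfies
\begin{gather*}
t^2\dv\Jcal=2\chi R+O(t|W|_2|f|_1^2),\\
\Jcal(t)=e(f)+O(|W|_1|f|_1^2),\qquad t^2\Jcal(u)\ge\tfrac12\chi^2-Ct|W|_1|f|_1^2 .
\end{gather*}
\end{proposition}

\begin{proof}
By \eqref{eq:flat} and \eqref{eq:Y}, up to $O(t|W|_2|f|_1^2)$ we have
\[
t^2\dv\Jcal=2\chi\del_t\chi-2t^{-1}\chi^2-2L_a(\chi g^{ab}L_bf)+4\chi y_ag^{ab}L_bf+2g^{ab}XL_af\,L_bf+(2t+2u)Q .
\]
Insert $L_a\chi=(X+t+u)L_af+y_a\chi+O(t|W|_2|f|_1)$. The terms containing $Q$ or $XL_af$ cancel. By \eqref{eq:dtchi}, what remains is
\[
2\chi\big(R+(S+1)f+y_ag^{ab}L_bf-t^{-1}\chi\big).
\]
Since $t^{-1}\chi=(S+1)f+y\cdot Lf+O(|W|_1|f|_1)$, the first identity follows. Similarly, up to $O(|W|_1|f|_1^2)$,
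\[
\Jcal(t)=(t^{-1}\chi-y\cdot Lf)^2+|Lf|^2+\big(|y|^2|Lf|^2-(y\cdot Lf)^2\big)=e(f).
\]
Finally, we have the exact formula
\[
t^2\Jcal(u)=(1+|y|^2-g^{ab}y_ay_b)\chi^2+g^{ab}(\chi y_a+uL_af)(\chi y_b+uL_bf)+Q\,Yu,
\]
which gives the lower bound.
\end{proof}

\subsection{Corrections to the current}

By \eqref{eq:R} and \eqref{eq:N4}, the main terms of $R$ have the form $\del_tH_1+VH_2$. The next lemma integrates such terms against $\chi$. We say that a current $\Jcal'$ has \emph{size} $H$ if
\begin{equation}\label{eq:size}
|\Jcal'(t)|\lesssim H|f|_1,\qquad t^2|\Jcal'(u)|\lesssim H|\chi|+(1+t|W|_1)H|f|_1 .
\end{equation}

\begin{lemma}\label{lem:corr}
Let $V$ be any tame field, and put $\mathcal E=t(1+|W|_2)|f|_1+t^2|\Box_gf|$.

\emph{(i)} Given smooth functions $H_1,H_2$, let $H=u|H_1|+u^2|H_2|$. There is a current $\Jcal'$ of size $H$ such that
\[
\chi(\del_tH_1+VH_2)=t^2\dv\Jcal'+g^{ab}L_aH_1\,L_bf+XH_2\,Vf+O(H\mathcal E).
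\]

\emph{(ii)} Given a smooth function $\varrho$, let $H=u|\varrho||f|_1$. There is a current $\Jcal'$ of size $H$ such that
\[
\chi\big(\del_t(\varrho Vf)-V(\varrho\,\del_tf)\big)=t^2\dv\Jcal'+O\big((|\varrho|_1+|X\varrho|)|f|_1^2+H\mathcal E\big).
\]
\end{lemma}

\begin{proof}
For (i), take
\[
\Jcal'=t^{-2}\big(\chi H_1\del_t+\chi H_2V-H_1g^{ab}(L_bf)L_a-H_2(Vf)X\big).
\]
The bounds \eqref{eq:size} follow from $|Xt|\lesssim t^2$ and $|Xu|\lesssim u^2+t|W|_1$. Moreover,
\begin{align*}
t^2\dv\Jcal'&=\chi(\del_tH_1+VH_2)-g^{ab}L_aH_1\,L_bf-XH_2\,Vf\\
&\quad+H_1\big(\del_t\chi-L_a(g^{ab}L_bf)\big)+H_2(V\chi-XVf)+O(H\mathcal E).
\end{align*}
Both brackets on the second line are $O(\mathcal E)$, by \eqref{eq:dtchi} and \eqref{eq:Y}.

For (ii), apply (i) with $H_1=\varrho Vf$ and $H_2=-\varrho\,\del_tf$. By \eqref{eq:Xdt}, and up to the error allowed in (ii),
\[
g^{ab}L_aH_1\,L_bf+XH_2\,Vf=\varrho\,g^{ab}\big(L_aVf\,L_bf-L_aL_bf\,Vf\big).
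\]
Up to the same error, the right side equals $t^2\dv\Jcal''$, where
\[
\Jcal''=t^{-2}\varrho\big(QV-(Vf)g^{ab}(L_bf)L_a\big).
\]
This current also has size $H$, and we add it to $\Jcal'$.
\end{proof}

\section{Proof of the uniform energy bound}\label{sec:proof}

\paragraph{Regularized solutions.}
Fix $\sigma=\min(N-7/4,\,1/8)$, $\delta=\sigma/100$, and an even integer $M\ge4N+4$. The letters $\lambda,\mu,\nu$ denote dyadic numbers. We may assume that $\eps>0$.

Choose a real $\varphi\in C_c^\infty(\{r<1\})$ with $\widehat\varphi(\omega)=1+O(|\omega|^M)$. For $\lambda\ge2$, let $w^\lambda$ be the smooth solution of \eqref{eq:main} with data $\lambda^2\varphi(\lambda\,\cdot)*(w_0,w_1)$. By finite speed of propagation, it is supported in $\{r\le t-1+1/\lambda\}\subset\Kcal$. Set $w^1=0$ and $\psi^\lambda=w^\lambda-w^{\lambda/2}$. The frequency envelope
\[
c_\lambda^2=\int\min\Big(\frac{\langle\omega\rangle}\lambda,\frac\lambda{\langle\omega\rangle}\Big)\langle\omega\rangle^{2N}\big(\langle\omega\rangle^2|\widehat w_0|^2+|\widehat w_1|^2\big)\,d\omega
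\]
satisfies $\sum c_\lambda^2\lesssim\eps^2$, and $c_\nu\le(\lambda/\nu)^{1/2}c_\lambda$ for $\nu\le\lambda$. We claim that
\begin{equation}\label{eq:data}
\|\psi^\lambda(2)\|_{(j+1)}\lesssim c_\lambda\lambda^{j-N},\qquad0\le j\le2M.
\end{equation}
For the $H^{j+1}\times H^j$ norm of the data, this follows from Plancherel's theorem. By the equation, any spacetime derivative of order $j+1$ of a solution is a sum of products $c(\del w)\nabla^{j_1}\del w\cdots\nabla^{j_l}\del w$, with $c$ smooth and $\sum j_i=j$. In the difference of two such products, we estimate the factor containing $\psi^\lambda$ in $L^2$. For the other factors we use $|\nabla^i\del w^\nu(2)|\lesssim\eps\nu^i$. This proves \eqref{eq:data}.

\paragraph{Bootstrap assumptions and their consequences.}
Fix dyadic numbers $\Lambda,t^*\ge4$, and let
\[
F(t)=\sum_{2\le\nu\le\Lambda}F_\nu(t),\qquad F_\nu(t)=\sum_{j=1}^{M+2}\nu^{2-j}\sup_x|\psi^\nu|_j .
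\]
Let $C_1$ be a large constant and $\eps_1=C_1\eps$. We take $\eps$ so small that $C_1\eps_1^{1/4}\le1$. Assume that the solutions $w^\lambda$, $2\le\lambda\le\Lambda$, exist on $[2,t^*]$ and satisfy there
\begin{align}
\|\psi^\lambda(t)\|_{(j+1)}&\le C_1c_\lambda\lambda^{j-N}t^\delta,&&0\le j\le2M,\label{eq:B1}\\
\big\|(\tau u)^{-1}(K+\tau)\Gamma^I\psi^\lambda\big\|_{L^2_{\tau,x}([2,t]\times\RR^2)}&\le C_1c_\lambda\lambda^{|I|-N}t^{2\delta},&&|I|\le2M,\label{eq:B2}\\
\|F\|_{L^4([t,t+1])}&\le\eps_1^{1/2}t^{-\sigma/4},&&t\le t^*-1.\label{eq:B3}
\end{align}
Until the bootstrap is closed, implicit constants depend only on $N$, $P$ and $\varphi$.

Fix $\lambda\le\Lambda$. We write $W=w^\lambda$ and $A=A(t)=C_1c_\lambda t^\delta$, and we let $g$ be the metric of $W$. Summation over frequencies, Lemma \ref{lem:sob}(i) and the definition of $F$ give
\begin{align}
\|w^\nu\|_{(j+1)}&\lesssim A\lambda^{j-N},&&\nu\le\lambda,\quad N+1\le j\le2M,\label{eq:W}\\
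|\psi^\nu|_j&\lesssim\eps_1\nu^{j-N}t^\delta s^{-1},&&1\le j\le2M-1,\label{eq:pt}\\
|w^\nu|_j&\le\nu^{j-2}F,&&2\le j\le M+2.\label{eq:WF}
\end{align}
In particular $|W|_1\lesssim\eps_1t^{-1/2+\delta}$, so Sections \ref{sec:basic} and \ref{sec:conf} apply. We also have
\begin{equation}\label{eq:prod}
\big\||w^\nu|_i|\psi^\lambda|_j\big\|\lesssim FA\lambda^{i+j-3-N},\qquad \nu\le\lambda,\quad i\ge2,\quad j\ge1,\quad i+j\le M+5 .
\end{equation}
If $i\le M+2$, this follows from \eqref{eq:WF} and \eqref{eq:B1}. Otherwise $j\le2$, and we use \eqref{eq:W} together with $|\psi^\lambda|_j\le\lambda^{j-2}F$.

For $\mu\le\lambda$, the difference $d=W-w^\mu$ solves $\Box d=\Ncal(W,d)+\Ncal(d,w^\mu)$. By \eqref{eq:comm} and \eqref{eq:N3}, for $|I|\le n$,
\begin{equation}\label{eq:d}
|\Box_g\Gamma^Id|\lesssim t^{-1}\sum_{\substack{i+j=n+3\\ i\ge2,\ j\ge1}}(|W|_i+|w^\mu|_i)|d|_j,
\qquad
|\Box_g\Gamma^IW|\lesssim t^{-1}\sum_{\substack{i+j=n+3\\2\le i\le j}}|W|_i|W|_j .
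\end{equation}

We normalize the functions that occur in the commuted equations. An \emph{unknown of order $n$} is a function of one of the forms
\[
\lambda^{N-n}\Gamma^I\psi^\lambda\quad(|I|\le n\le M),\qquad \lambda^{N-n}\Gamma^IW\quad(|I|\le n,\ M/2\le n\le2M).
\]
It is \emph{principal} if $|I|=n$ and, in the second case, $n>M$. A \emph{coefficient} is a function of one of the forms
\[
\lambda^{-k}\Gamma^J\psi^\lambda\quad(|J|\le k\le M),\qquad\lambda^{-k}\Gamma^JW\quad(|J|\le k,\ 1\le k\le M).
\]

\begin{lemma}\label{lem:unknown}
Every coefficient $v$ satisfies $\lambda|v|_1+|v|_2\lesssim F$. Every unknown $f$ satisfies
\[
\|f\|_{(1)}\lesssim A,\qquad\|\Box_gf\|\lesssim t^{-1}FA,
\]
and also $\|f\|_{(2)}\lesssim\lambda A$ if its order is less than $2M$. If $f$ is principal, then
\begin{equation}\label{eq:lin}
\Box f-\Bcal(W,f)=\sum\Bcal'(v,f'),
\end{equation}
where the sum is finite, each $v$ is a coefficient, and each $f'$ is an unknown of order less than $2M$.
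\end{lemma}

\begin{proof}
Among the estimates, only the one for $\Box_gf$ needs an argument. For the first kind of unknown it follows from \eqref{eq:d} and \eqref{eq:prod}. For the second kind, the indices in the second sum of \eqref{eq:d} satisfy $i\le M+1$ and $j-1\ge M/4\ge N+1$. Thus \eqref{eq:WF} and \eqref{eq:W} apply.

Now apply $\Gamma^I$, with $|I|=n$, to $\Box\psi^\lambda=\Bcal(W,\psi^\lambda)-\frac12\Bcal(\psi^\lambda,\psi^\lambda)$. This gives
\begin{equation}\label{eq:psi}
\Box\Gamma^I\psi^\lambda-\Bcal(W,\Gamma^I\psi^\lambda)=\sum_{|J'|<n}\Bcal'(\Gamma^JW,\Gamma^{J'}\psi^\lambda)+\sum\Bcal'(\Gamma^J\psi^\lambda,\Gamma^{J'}\psi^\lambda),
\end{equation}
with $|J|+|J'|\le n$ in both sums. Taking $k=n-|J'|$, we obtain \eqref{eq:lin}. The equation $\Box W=\frac12\Bcal(W,W)$ produces instead the terms $\Bcal'(\Gamma^JW,\Gamma^{J'}W)$ with $|J|\le|J'|<n$ and $|J|+|J'|\le n$. In this case we take $k=\max(1,|J|)\le n/2$, and $f'$ has order $n-k\ge M/2$.
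\end{proof}

\paragraph{Improved estimates.}

\begin{proposition}\label{prop:energy}
For $|I|\le M$, we have $\|\del\Gamma^I\psi^\lambda(t)\|\lesssim c_\lambda\lambda^{|I|-N}$.
\end{proposition}

\begin{proof}
Let $f=\lambda^{N-|I|}\Gamma^I\psi^\lambda$. By \eqref{eq:data}, Lemmas \ref{lem:energy} and \ref{lem:unknown}, and \eqref{eq:B3},
\[
\|\del f(t)\|\lesssim c_\lambda+C_1c_\lambda\int_2^t\tau^{-1+\delta}F\,d\tau\lesssim(1+C_1\eps_1^{1/2})c_\lambda\lesssim c_\lambda.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:F}
We have $\|F\|_{L^4([t,t+1])}\lesssim\eps_1t^{-\sigma/4}$.
\end{proposition}

\begin{proof}
Take $\eta=\sigma/2$. By Proposition \ref{prop:energy} and interpolation, the Sobolev norms in \eqref{eq:SThyp} are at most $C\sum c_\nu\nu^{7/4+\eta-N}\lesssim\eps$. Together with \eqref{eq:B3}, this proves \eqref{eq:SThyp} on every interval of length $\tau_0$ in $[2,t^*]$.

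Let $1\le j\le M+2$ and $z=\Gamma^I\psi^\lambda$ with $|I|\le j$. By \eqref{eq:psi} and \eqref{eq:div}, Lemma \ref{lem:str} applies with
\[
|Z|\lesssim\sum_{i=2}^{j+1}(|W|_i+|w^{\lambda/2}|_i)|\psi^\lambda|_{j+2-i}.
\]
From \eqref{eq:B1}, \eqref{eq:prod} and \eqref{eq:d} we obtain
\[
\|z\|+\|Z\|+\lambda^{-1}\big(\|\del z\|+\|\Box_gz\|\big)\lesssim(1+F)A\lambda^{j-1-N}.
\]
Hence $\|F_\lambda\|_{L^4([t,t+1])}\lesssim\eps_1t^\delta\lambda^{7/4+\eta-N}\le\eps_1t^\delta\lambda^{-\sigma/2}$. We use this bound for $\lambda>t$. For $\lambda\le t$, \eqref{eq:pt} gives $F_\lambda\lesssim\eps_1\lambda^{1/4}t^{-1/2+\delta}$. The total is $O(\eps_1t^{-\sigma/2+\delta})$.
\end{proof}

In the region $t\ge2u$ we use the coordinates $(t,u,\theta)$, in which $dx=\frac t2\,du\,d\theta$. Let $D$ be the derivative in $t$ with $u$ and $\theta$ fixed. Evaluating both sides on the coordinates shows that $4r^2D=(1+|y|^2)K-u^2\del_t$. Consequently
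\begin{equation}\label{eq:D}
|D(t^{1/2}f)|=\frac{t^{1/2}}{4r^2}\big|(1+|y|^2)(K+t)f-u^2\del_tf-uf\big|\lesssim t^{-3/2}\big(|(K+t)f|+u|f|_1\big).
\end{equation}
The next lemma provides the ghost weight. Its bound contains no factor $t^\delta$.

\begin{lemma}\label{lem:beta}
There is a function $\beta(u)\ge0$ with $\|\beta\|_{L^2(du)}\lesssim\eps_1$ such that, for $2\le t\le t^*$,
\[
\sum_{\nu\le\min(t,\Lambda)}\ \sum_{j=1}^{M+2}\nu^{2-j}|\psi^\nu|_j\le t^{-1/2}u^{3/4}\beta(u).
\]
\end{lemma}

\begin{proof}
Let $f=\nu^{2-j}\Gamma^I\psi^\nu$ with $|I|\le j$, and put $\Phi=t^{1/2}f$ and $a=\eps_1\nu^{1-N}$. We shall prove that
\begin{equation}\label{eq:beta}
\int u^{-3/2}\sup_{t\ge\nu,\ \theta}\Phi^2\,du\lesssim a^2\nu^{3/2+3\delta}.
\end{equation}
The right side is at most $\eps_1^2\nu^{-\sigma}$. The lemma then follows by taking $\beta$ to be the sum of the functions $u^{-3/4}\sup|\Phi|$.

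By \eqref{eq:B1} and \eqref{eq:pt},
\begin{equation}\label{eq:Phi}
\|f\|+\nu^{-1}\|\Omega f\|\lesssim at^\delta,\qquad|\Phi|+\nu^{-1}|\del_\theta\Phi|\lesssim\nu at^\delta u^{-1/2}.
\end{equation}
At points with $\nu\le t\le2u$ we have $u\ge\nu/2$. By the second bound, these points contribute $O(a^2\nu^{1/2+2\delta})$ to \eqref{eq:beta}.

For $t\ge t_u:=\max(\nu,2u)$, the Sobolev inequality on the circle gives
\[
\sup_\theta\Phi^2\lesssim\Xi(t,u):=\int\big(\nu\Phi^2+\nu^{-1}(\del_\theta\Phi)^2\big)d\theta\le\Xi(t_u,u)+\int_{t_u}^{t^*}|D\Xi|\,dt .
\]
We use the first bound in \eqref{eq:Phi} for $u\le\nu/2$ and the second for $u\ge\nu/2$, and find
\[
\int u^{-3/2}\Xi(t_u,u)\,du\lesssim a^2\nu^{1+2\delta}+a^2\nu^3\int_{\nu/2}^\infty u^{-5/2+2\delta}du\lesssim a^2\nu^{3/2+2\delta}.
\]
Next consider the region $T\le t\le2T$, $t\ge2u$, with the measure $dt\,du\,d\theta$. There $\Phi$ and $\nu^{-1}\del_\theta\Phi$ have $L^2$ norm $O(aT^{1/2+\delta})$. By \eqref{eq:D}, \eqref{eq:B1} and \eqref{eq:B2}, the functions $u^{-1}D\Phi$ and $(\nu u)^{-1}D\del_\theta\Phi$ have $L^2$ norm $O(\nu aT^{-1+2\delta})$. The integral of $u^{-1}|D\Xi|\,dt\,du$ over this region is therefore $O(a^2\nu^2T^{-1/2+3\delta})$. Summing over dyadic $T\ge\nu$ proves \eqref{eq:beta}.
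\end{proof}

\begin{proposition}\label{prop:conf}
The estimates \eqref{eq:B1} and \eqref{eq:B2} hold with $C_1$ replaced by a constant independent of $C_1$, $\Lambda$ and $t^*$.
\end{proposition}

\begin{proof}
Let $f$ be a principal unknown. We use the notation of Section \ref{sec:conf}. Fix a dyadic $T\in[2,t^*)$ and let $T\le t\le2T$. We call a function \emph{negligible} if its $L^1(\RR^2)$ norm is $O(t(F+\eps_1)A^2)$.

\smallskip\noindent\textbf{Step I. Splitting the coefficients.}
Write $W=W_\lo+W_\hi$ and, for each coefficient, $v=v_\lo+v_\hi$. The low parts collect the contributions of the $\psi^\nu$ with $\nu\le T$. By Lemma \ref{lem:beta} and \eqref{eq:pt},
\begin{equation}\label{eq:lo}
|W_\lo|_2+\lambda|v_\lo|_1+|v_\lo|_2\lesssim t^{-1/2}u^{3/4}\beta_T(u),\qquad\beta_T:=\min(\beta,\ \eps_1T^{1/4-\sigma/2}).
\end{equation}
A nonzero high part has the form $h=\lambda^{-k}\Gamma^Jd$, where $|J|\le k\le M$ and $d=W-w^\mu$ with $\mu\ge T$. By \eqref{eq:pt},
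\[
|d|_j\lesssim\eps_1\lambda^{j-1}T^{1-N}t^{-1/2+\delta}\lesssim\eps_1\lambda^{j-1}t^{-1},\qquad1\le j\le M+1 .
\]
Then \eqref{eq:d} and \eqref{eq:WF} give $t^2|\Box_gh|\lesssim\eps_1F$. Using \eqref{eq:Xdt}, we conclude that $h=W_\hi$ and $h=v_\hi$ satisfy
\begin{equation}\label{eq:hi}
|h|_1\lesssim\eps_1t^{-1},\qquad|h|_2\lesssim F,\qquad|X\del_th|\lesssim F+\eps_1 .
\end{equation}
As for $v$ itself, we also have $\lambda|v_\hi|_1\lesssim F$.

\smallskip\noindent\textbf{Step II. The low part.}
With the sum taken from \eqref{eq:lin}, set
\[
R_\hi=t\big(\del_t^2W_\hi\,Vf-V\del_tW_\hi\,\del_tf\big)-t^2\sum\Bcal'(v_\hi,f').
\]
Let $\Theta=|f|_1+\sum(|f'|_1+\lambda^{-1}|f'|_2)$, so that $\|\Theta\|\lesssim A$. From \eqref{eq:R}, \eqref{eq:N3}, \eqref{eq:lo} and \eqref{eq:hi},
\[
|R-R_\hi|\lesssim t^{1/2}\beta_T\Theta+(F+\eps_1)|f|_1 .
\]
Since $\eps_1t\Theta^2$ is negligible and $|\chi|\lesssim t|f|_1$, it follows that
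\begin{equation}\label{eq:lowerr}
2|\chi(R-R_\hi)|\le\tfrac18\eps_1^{-1}\beta_T^2\chi^2+\text{negligible terms}.
\end{equation}

\smallskip\noindent\textbf{Step III. The high part.}
We claim that there is a current $\Jcal'$ of size $\eps_1\Theta$ such that
\begin{equation}\label{eq:hierr}
\chi R_\hi=t^2\dv\Jcal'+\text{negligible terms}.
\end{equation}
By Lemma \ref{lem:unknown}, $\|\mathcal E\|\lesssim t(1+F)A$. The error $H\mathcal E$ in Lemma \ref{lem:corr} is therefore negligible whenever $H\lesssim\eps_1\Theta$.

For the first term of $R_\hi$, let $\varrho=t\del_tW_\hi$. By \eqref{eq:hi},
\[
u|\varrho|\lesssim\eps_1,\qquad|\varrho|_1+|X\varrho|\lesssim t(F+\eps_1).
\]
This term equals $\del_t(\varrho Vf)-V(\varrho\,\del_tf)+O(\eps_1|f|_1)$, so Lemma \ref{lem:corr}(ii) handles it.

For a term $t^2\Bcal'(v_\hi,f')$, we use \eqref{eq:N4} with the fields $V_1',V'$ that belong to $\Bcal'$. It gives
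\[
t^2\Bcal'(v_\hi,f')=\del_tH_1+V'H_2+O\big((F+\eps_1)\Theta\big),
\]
where
\[
H_1=t(V_1'v_\hi\,\del_tf'+V_1'f'\,\del_tv_\hi),\qquad H_2=t\,\del_tv_\hi\,\del_tf'.
\]
We have $u|H_1|+u^2|H_2|\lesssim t|v_\hi|_1|f'|_1\lesssim\eps_1\Theta$ and
\[
|LH_1|\lesssim t\big(|v_\hi|_2|f'|_1+|v_\hi|_1|f'|_2\big)\lesssim tF\Theta .
\]
Applying \eqref{eq:Xdt} to $f'$, we also find
\begin{align*}
|XH_2|&\lesssim t|X\del_tv_\hi||f'|_1+t|v_\hi|_1\big(|f'|_2+t|f'|_1+t^2|\Box_gf'|\big)\\
&\lesssim t(F+\eps_1)\Theta+\eps_1t^2|\Box_gf'| .
\end{align*}
Hence $\|LH_1\|+\|XH_2\|\lesssim t(F+\eps_1)A$. Lemma \ref{lem:corr}(i) now completes the proof of \eqref{eq:hierr}.

\smallskip\noindent\textbf{Step IV. The weighted estimate.}
Define
\[
q(u)=\int_{1/2}^u\Big(\frac\delta{4\tau^2}+\frac{\beta_T(\tau)^2}{\eps_1}\Big)d\tau .
\]
Then $0\le q\le\delta/2+C\eps_1\le\delta\log2$, and $0\le q'\lesssim T^{1/2-\sigma}$. In particular $q'\lesssim t$ and $q'|W|_1\lesssim\eps_1$. Let $\widetilde\Jcal=\Jcal-2\Jcal'$. By Proposition \ref{prop:J}, \eqref{eq:size}, \eqref{eq:lowerr} and \eqref{eq:hierr}, up to negligible terms we have
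\[
t^2\dv\widetilde\Jcal\le\tfrac18q'\chi^2,\qquad t^2q'\widetilde\Jcal(u)\ge\tfrac14q'\chi^2 .
\]
Moreover $\widetilde\Jcal(t)=e(f)+O(\eps_1\Theta^2)$. Put $E(t)=\int e(f)\,dx$, and integrate the identity
\[
\dv(e^{-q}\widetilde\Jcal)=e^{-q}\big(\dv\widetilde\Jcal-q'\widetilde\Jcal(u)\big)
\]
over $[T,t]\times\RR^2$. By \eqref{eq:B3}, all errors together are $O(\eps_1^{1/2}A(T)^2)$, and $\eps_1^{1/2}A(T)^2\le c_\lambda^2T^{2\delta}$. We obtain
\[
E(t)+\frac\delta{32}\int_T^t\!\!\int\frac{\chi^2}{\tau^2u^2}\,dx\,d\tau\le2^\delta E(T)+Cc_\lambda^2T^{2\delta}.
\]

By \eqref{eq:data}, $\|f(2)\|_{(1)}\lesssim c_\lambda$. Iterating over dyadic $T$ gives
\[
E(t)+\int_2^t\!\!\int\frac{\chi^2}{\tau^2u^2}\,dx\,d\tau\lesssim c_\lambda^2t^{2\delta},\qquad 2\le t\le t^*.
\]
The identity $\frac d{dt}\|f\|^2=\frac2t\int f\,(S+1)f\,dx$ then yields $\|f\|\lesssim c_\lambda t^\delta$, and hence $\|f\|_{(1)}\lesssim c_\lambda t^\delta$. Since $|(K+t)f|\le|\chi|+Ct^{1/2+\delta}|f|_1$, the norm of $(\tau u)^{-1}(K+\tau)f$ in $L^2([2,t]\times\RR^2)$ is $O(c_\lambda t^{2\delta})$.

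These are the required bounds for $\Gamma^I\psi^\lambda$ when $|I|\le M$. When $M<|I|\le2M$, we apply them to $\Gamma^Iw^\lambda$ and to $\Gamma^Iw^{\lambda/2}$ and subtract.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step I. Existence, uniqueness and scattering.}
Choose $C_1$ large and then $\eps_0$ small. Propositions \ref{prop:F} and \ref{prop:conf} improve \eqref{eq:B1}--\eqref{eq:B3} by a factor $1/2$. They remain valid if the data are multiplied by $\vartheta\in[0,1]$ while $c_\lambda$ and $\eps$ are kept fixed. Consider the set of $\vartheta$ for which the finitely many solutions $w^\lambda$, $\lambda\le\Lambda$, exist on $[2,t^*]$ and satisfy \eqref{eq:B1}--\eqref{eq:B3}. It contains $0$. It is closed because of the uniform $H^{2M+1}$ bounds and the classical continuation criterion. It is open because of the improved estimates and the stability of smooth solutions. So it contains $1$.

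The numbers $\Lambda$ and $t^*$ were arbitrary. By monotone convergence, all the estimates above hold with $\Lambda=t^*=\infty$. From now on, constants may depend on $C_1$.

Let $w=\sum\psi^\lambda$. By Proposition \ref{prop:energy} and Lemma \ref{lem:sob}(ii), for $|I|<N$ the series $\sum\del\Gamma^I\psi^\lambda$ converges in $H^{N-|I|}$, uniformly in $t$, and its sum has norm $O(\eps)$. By \eqref{eq:B1} and \eqref{eq:B3}, the series for $w$ converges in $L^\infty_{\rm loc}L^2$, and the series for $\del^2w$ converges in $L^4_{\rm loc}L^\infty$. Hence $w$ solves \eqref{eq:main}, has the stated regularity and support, and satisfies \eqref{eq:top} for $|I|<N$.

If $\tilde w$ is another solution in the same class, then $d=w-\tilde w$ solves $\Box d-\Ncal(w,d)=\Ncal(d,\tilde w)$. The standard energy estimate and Gronwall's inequality give $d=0$.

By \eqref{eq:N3} and \eqref{eq:prod}, $\|\Box w^\lambda\|_{H^M}\le C_\lambda t^{-1+\delta}F$, which is integrable in time. So each $w^\lambda$ scatters in the norm $\|\del\,\cdot\,\|_{H^N}$. The free evolution preserves this norm, and $w^\lambda\to w$ in this norm uniformly in time. Therefore $w$ scatters as well.

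\smallskip\noindent\textbf{Step II. The case $|I|=N$.}
Suppose that $N$ is an integer. Let $|J|=N+1$ and $\nu\le\mu$. Integrating one vector field by parts and using \eqref{eq:B1}, also for the boundary terms, we get
\[
\Big|\int_T^{2T}\!\!\int\Gamma^J\psi^\mu\,\Gamma^J\psi^\nu\,dx\,dt\Big|\lesssim T^{1+2\delta}c_\mu c_\nu\,\frac\nu\mu .
\]
The terms of lower order are absolutely summable. By Schur's test, $W=w^\lambda$ therefore satisfies
\begin{equation}\label{eq:avg}
\int_T^{2T}\|W\|_{(N+1)}^2\,dt\lesssim\eps^2T^{1+2\delta},
\end{equation}
uniformly in $\lambda$. If $i+j=N+3$, $i,j\ge3$ and $\nu\le\mu$, then $\||\psi^\nu|_i|\psi^\mu|_j\|\lesssim\eps t^\delta F_\nu(\nu/\mu)^{i-2}$. Summing over $\mu$ and $\nu$ gives $\||W|_i|W|_j\|\lesssim\eps t^\delta F$. For $|I|=N$, Lemma \ref{lem:energy} and \eqref{eq:d} now yield
\[
\|\del\Gamma^IW(t)\|\lesssim\|\del\Gamma^IW(2)\|+\int_2^\infty\tau^{-1}F\,\big(\|W\|_{(N+1)}+\eps\tau^\delta\big)d\tau .
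\]
The first term is $O(\eps)$, by the equation and Moser's inequalities. The integral is $O(\eps)$, by \eqref{eq:B3}, \eqref{eq:avg} and the Cauchy--Schwarz inequality on dyadic intervals. Passing to the weak limit as $\lambda\to\infty$ completes the proof of \eqref{eq:top}.

\smallskip\noindent\textbf{Step III. Decay of the increments.}
We show that
\begin{equation}\label{eq:incr}
|\psi^\nu|_1\lesssim\eps\,\nu^{-3/4}(\nu u)^{12\delta}s^{-1}.
\end{equation}
For $t\le t_1:=(4\nu u)^{12}$, this follows from \eqref{eq:pt}. Let $f=\Gamma^I\psi^\nu$ with $|I|\le1$. By \eqref{eq:flat}, \eqref{eq:N3} and \eqref{eq:pt},
\[
|\del_t(K+t)f|=|L_aL_af+(S+1)f-t^2\Box f|\lesssim\eps\nu^2t^{2\delta}.
\]
Integration in $t$ from the boundary of $\Kcal$ gives $|(K+t)f|\lesssim\eps\nu^2ut^{2\delta}$. By \eqref{eq:D}, $|D(t^{1/2}f)|\lesssim\eps\nu^2ut^{-5/4}$. The integral of this bound over $t\ge t_1$, at fixed $u$, is $O(\eps\nu^{-1}u^{-2})$. This proves \eqref{eq:incr}.

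\smallskip\noindent\textbf{Step IV. Sharp decay.}
For \eqref{eq:decay} it suffices to prove $|w|_1\lesssim\eps s^{-1}$. Fix a point $\bar p=(\bar t,\bar x)$, and let $\bar s,\bar u,\bar y$ be the values of $s,u,y$ there. By \eqref{eq:incr} we may assume that $\bar u$ is large. Choose $\lambda\sim\bar u^{1/2}$ and let $W=w^\lambda$. Then \eqref{eq:incr} gives $|w-W|_1\lesssim\eps\bar s^{-1}$ at $\bar p$. It remains to estimate $f(\bar p)$ for $f=\Gamma^IW$, $|I|\le1$.

Let $\Box^{-1}$ be the retarded inverse of $\Box$. Up to a constant, its kernel at $\bar p$ is $\mathcal G=((\bar t-t)^2-|\bar x-x|^2)^{-1/2}$, restricted to the past cone of $\bar p$. In the part of this cone that lies in $\Kcal$ we have $a:=u/\bar u\le1$, because $u$ increases along future causal curves. A computation gives
\begin{equation}\label{eq:kernel}
(\bar s\,\mathcal G)^{-2}=1+\frac{tu}{\bar t\bar u}-\frac{2t}{\bar u}(1-y\cdot\bar y)=\frac{(1-a)^2-|y-a\bar y|^2}{1-|y|^2}.
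\end{equation}
Let $\zeta=\zeta(t/\bar u)$ equal $1$ for $t\le\bar u/20$ and $0$ for $t\ge\bar u/10$.

On the support of $\zeta$ in $\Kcal$, we have $\mathcal G\lesssim\bar s^{-1}$ and $|\del(\zeta\mathcal G)|\lesssim(\bar s\bar u)^{-1}$. The data of $f$ therefore contribute $O(\eps\bar s^{-1})$ to $f(\bar p)$. By \eqref{eq:div} and Proposition \ref{prop:energy}, $\Box f=\del_\alpha Z^\alpha$ with $\|Z(t)\|_{L^1}\lesssim\eps^2$. After an integration by parts, the source $\zeta\Box f$ is seen to contribute $O(\eps^2\bar s^{-1})$.

For the remaining source we use the following fact. If $G$ is supported in $\Kcal\cap\{t\ge\bar u/20\}$ and $|G|\le t^{-2}b(u)$, then
\begin{equation}\label{eq:conv}
|\Box^{-1}G(\bar p)|\lesssim\bar s^{-1}\int_{1/2}^{\bar u}b(u)\,du .
\end{equation}
To prove it, note that $t^{-2}dt\,dx=(1-|y|^2)^{-1}du\,dy$. At fixed $u$, substitute $y=a\bar y+(1-a)z$, where $|z|<1$. Let $\rho=1-|z|^2$, and let $\theta$ be the angle of $z$ measured from a line through $0$ and $\bar y$. Then
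\[
1-|y|^2\ge(1-a)(\rho+a|z-\bar y|^2)\gtrsim(1-a)(\rho+a\sin^2\theta).
\]
The condition $t\ge\bar u/20$ means that $1-|y|^2\le20a$, and so it forces $\rho\le21a$. By \eqref{eq:kernel}, the integral of $\bar s\,\mathcal G\,(1-|y|^2)^{-1}dy$ over this set is at most
\[
C\int_0^{2\pi}\!\!\int_0^{21a}\rho^{-1/2}(\rho+a\sin^2\theta)^{-1/2}\,d\rho\,d\theta .
\]
This is finite and independent of $a$, which proves \eqref{eq:conv}.

The function $\Box f$ is a sum of terms $\Ncal'(v,W)$ and $\Ncal'(W,v)$, with $v=\Gamma^JW$ and $|J|\le1$. We estimate the former by \eqref{eq:N3}. In the latter we use \eqref{eq:N2} and move one $\del_t$ from $v$ to the whole product. This gives $(1-\zeta)\Box f=\del_tH+G$, where $G$ and $H$ are supported in $\{t\ge\bar u/20\}$ and
\[
|G|\lesssim t^{-1}u^{-2}|W|_2^2+t^{-2}u^{-1}|W|_2|W|_3,\qquad|H|_1\lesssim t^{-1}u^{-1}|W|_2|W|_3 .
\]
In this region $t\ge\lambda$ and $\lambda\lesssim t^{1/2}$. Lemma \ref{lem:beta} gives $|W|_j\le\lambda^{j-2}t^{-1/2}u^{3/4}\beta$ for $j=2,3$. Hence
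\[
|G|\lesssim t^{-2}\beta^2,\qquad|H|_1\lesssim\lambda u^{1/2}t^{-2}\beta^2 .
\]
By \eqref{eq:conv}, $|\Box^{-1}G(\bar p)|\lesssim\eps^2\bar s^{-1}$. Commuting the admissible fields with $\Box^{-1}$ and using \eqref{eq:conv} again, we get
\[
|\del_t\Box^{-1}H(\bar p)|\lesssim\bar u^{-1}|\Box^{-1}H|_1(\bar p)\lesssim\lambda\bar u^{-1/2}\eps^2\bar s^{-1}\lesssim\eps^2\bar s^{-1}.
\]
Thus $|f(\bar p)|\lesssim\eps\bar s^{-1}$, and \eqref{eq:decay} follows.
\end{proof}

\section{Proof of the optimality of the exponent}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\textbf{Step I. A background that destroys the null condition.}
A quadratic form vanishing on the null cone is a multiple of $m$. Since $P$ is not exceptional, there is a covector $p_*$ such that neither $P(p_*,\xi,\xi)$ nor $\ell(\xi)$ vanishes identically on the circle $\xi=(-1,\cos\theta,\sin\theta)$. Both are trigonometric polynomials, so their product is nonzero at some point $\xi_*$ of the circle.

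Let $p$ be an arbitrarily small nonzero multiple of $p_*$. The metric $g_p=m-P(p,\cdot,\cdot)$ has a null covector $\xi$ close to $\xi_*$. By \eqref{eq:null},
\[
P(\xi,\xi,\xi)=\ell(\xi)P(p,\xi,\xi)\ne0 .
\]
Subtract from $w$ the affine solution $p_0(t-2)+p_ax_a$. Then choose $g_p$-orthonormal affine coordinates centered at $(2,0)$, whose time coordinate is a positive multiple of $t-2$ and in which $\xi$ is proportional to $(-1,1,0)$. We again call them $(t,x)$. The equation becomes
\begin{equation}\label{eq:v}
\Box v=\tilde P^{\gamma\alpha\beta}\del_\gamma v\,\del_\alpha\del_\beta v,\qquad\tilde P(\xi,\xi,\xi)\ne0\quad\text{for }\xi=(-1,1,0).
\end{equation}
We shall construct smooth data for \eqref{eq:v}, supported in a fixed ball and arbitrarily small in $H^{11/4}\times H^{7/4}$, which have no $C^2$ solution on $[0,1]\times\{r\le4\}$.

This suffices. Equation \eqref{eq:v} is invariant under $v\mapsto\rho\,v(\cdot/\rho)$, and we fix $\rho$ small. In the original coordinates, we add the rescaled data to the data of the affine solution, the latter multiplied by a cutoff in $C_c^\infty(\{r<1\})$ which equals $1$ on $\{r\le1/2\}$. A $C^2$ solution of \eqref{eq:main} on $[2,3]\times\RR^2$ would then give a $C^2$ solution of \eqref{eq:v} on $[0,1]\times\{r\le4\}$.

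\smallskip\noindent\textbf{Step II. The data.}
For small $z$, let $\xi(z)=(-1-z,1,0)$, and write $g_\Ucal=m-\tilde P(\Ucal,\cdot,\cdot)$. Define the covector $\Ucal(z)$ by the differential equation
\[
\Ucal(0)=0,\qquad\Ucal'=\kappa\,\xi,\qquad\kappa=2g_\Ucal(\xi,\xi')/\tilde P(\xi,\xi,\xi).
\]
Then $g_\Ucal(\xi,\xi)=0$ for all small $z$. Also $\kappa(0)\ne0$, so the component $\Ucal_1$ is locally invertible.

Choose $h\in C_c^\infty(-1,1)$ with $h'(0)=0$, $h''(0)=1$ and $|h''(\tau)|\le1-\tau$ for $0\le\tau\le1$. Choose $\zeta\in C_c^\infty(\RR)$ equal to $1$ on $[-5,5]$. For large $n$, set
\[
v_0=-\frac{\kappa(0)}n\sum_{k=n+1}^{2n}4^{-k}h(2^kx_1)\,\zeta(2^{k/2}x_2),\qquad v_1=\Ucal_0\big(\Ucal_1^{-1}(\del_1v_0)\big).
\]
The $k$-th summand has $H^j$ norm $O(2^{k(j-11/4)})$ for $j=0,3$. By Lemma \ref{lem:sob}(ii) and Moser's inequality,
\[
\|v_0\|_{H^{11/4}}+\|v_1\|_{H^{7/4}}\lesssim n^{-1/2}.
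\]

\smallskip\noindent\textbf{Step III. A simple wave.}
For $\alpha\ge0$, let $z_0(\alpha)=\Ucal_1^{-1}(\del_1v_0(\alpha,0))$. Then $|z_0(\alpha)|\lesssim\alpha$, $z_0(\alpha)=0$ for $\alpha\ge2^{-n}$, and $z_0'(0)=-1$. Moreover, for large $n$,
\[
|z_0'(\alpha)|\le\frac{|\kappa(0)|}{|\kappa(z_0)|}(1-2^n\alpha)_+\le(1+C\alpha)(1-2^n\alpha)_+\le1 .
\]
The relation $x_1=\alpha+t(1+z_0(\alpha))$ therefore defines a smooth function $\alpha$ on $\{0\le t<1,\ x_1\ge t\}$. With $z=z_0(\alpha)$, we have
\[
d\alpha=\xi(z)/J,\qquad J=1+tz_0'(\alpha)\in[1-t,2].
\]
The derivative of $\Ucal(z)$ is $\kappa z_0'J^{-1}\xi\otimes\xi$. It is symmetric and has zero trace with respect to $g=g_{\Ucal(z)}$. So $\Ucal(z)=d\bar v$ for a solution $\bar v$ of \eqref{eq:v}, and
\begin{equation}\label{eq:blow}
\del_1^2\bar v(t,t,0)=-\kappa(0)/(1-t).
\end{equation}

\smallskip\noindent\textbf{Step IV. A domain of determinacy.}
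Let
\[
\Psi=\alpha-\frac{x_2^2}{20-10t},\qquad\mathcal D=\{0\le t<1,\ x_1\ge t,\ \Psi\ge0,\ r\le4-2t\}.
\]
On $\mathcal D\cap\{t=0\}$ we have $x_2^2\le20x_1$. There the cutoffs in $v_0$ equal $1$ on the supports of the corresponding factors $h$, so $(v_1,\nabla v_0)=d\bar v$.

With $b=x_2/(20-10t)$, we have $d\Psi=\xi/J-2b\,dx_2-10b^2dt$. On $\{\Psi=0\}$ we have $|z|\lesssim b^2$, and $z=0$ unless $b^2\le2^{-n}$. Hence $g(\xi,dt)=1+o(1)$ and $g(\xi,dx_2)=o(1)|b|$, uniformly as $n\to\infty$. For large $n$, it follows that on this surface
\[
g(d\Psi,d\Psi)\le-19b^2/J+5b^2\le0,\qquad g(d\Psi,dt)>0 .
\]
So the outward conormal $-d\Psi$ is causal and has the same time orientation as $dt$. The same is true of the outward conormal $dr+2dt$ on the rest of the lateral boundary.

Suppose that $v$ is a $C^2$ solution on $[0,1]\times\{r\le4\}$ with data $(v_0,v_1)$. Then $f=v-\bar v$ satisfies $|g^{\mu\nu}\del_\mu\del_\nu f|\lesssim|\del^2v||\del f|$. In the energy estimate for this equation on $\mathcal D\cap\{t\le t'\}$, $t'<1$, the lateral fluxes are nonnegative. Hence $\del f=0$ on $\mathcal D$. The points $(t,t,0)$ lie in the closure of the interior of $\mathcal D$, so \eqref{eq:blow} also holds for $v$. This contradicts the boundedness of $\del^2v$.
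\end{proof}

\end{document}
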